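\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}
\usepackage{enumitem}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\CNL}{\mathrm{CNL}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\rbar}{\overline{r}}
\newcommand{\ebar}{\overline{\epsilon}}
\newcommand{\frakg}{\mathfrak{g}}
\newcommand{\frakb}{\mathfrak{b}}
\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\frakq}{\mathfrak{q}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bB}{\mathbf{B}}
\DeclareMathOperator{\Spec}{Spec}
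\DeclareMathOperator{\coker}{coker}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[subsubsection]{Remark}

\title[Nearly ordinary deformation rings]{Nearly ordinary deformation rings of odd Galois representations and Tilouine's dimension conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Tilouine's conjecture on the Krull dimension of nearly ordinary deformation rings for odd mod $p$ Galois representations of totally real fields with values in an arbitrary simple group. We assume that $p$ and the residual image are large, and that the representation is Borel-valued and suitably regular at the places above $p$. The groups $F_4$ and $E_8$ are included. The same argument gives Mazur's dimension conjecture for these representations, and produces geometric lifts with prescribed local behaviour and no auxiliary ramification. No automorphic forms on the dual group are used: we show that a characteristic $p$ family of constant weight would give a curve in the special fibre of a deformation ring for a unitary group which is known to be finite.
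\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Let $\Gamma_{F,S}$ be the Galois group of a number field $F$ with ramification restricted to a finite set $S$ containing the places above a prime $p$, and let $\rhobar$ be a mod $p$ representation of $\Gamma_{F,S}$ with values in a reductive group $G$. Obstruction theory and the Euler characteristic formula give a lower bound for the Krull dimension of the universal deformation ring of $\rhobar$. Mazur \cite{Mazur} asked, for $G=\GL_n$ and $\rhobar$ absolutely irreducible, whether this bound is attained. For $n=1$ this is Leopoldt's conjecture. Tilouine \cite{Tilouine} introduced, for general $G$, the \emph{nearly ordinary} deformation rings, which classify deformations whose restrictions to the decomposition groups above $p$ remain inside prescribed parabolic subgroups. He conjectured that these too have the dimension predicted by the Euler characteristic. When $F$ is totally real, $\rhobar$ is odd and the parabolics are Borel subgroups, the predicted dimension is that of weight space. One then expects the deformation ring to be finite and flat over an Iwasawa algebra, as Hida's Hecke algebra is.

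For $\GL_2$ this follows in many cases from $R=\mathbb{T}$ theorems. Khare and Wintenberger \cite{KW} saw that potential modularity suffices. It gives a finiteness statement, which combines with B\"ockle's presentations \cite{Bockle} as in de Jong's work on function fields \cite{deJong}. The corresponding finiteness theorems for unitary and symplectic groups are due to Geraghty \cite{Geraghty}, Gee--Geraghty \cite{GG}, Thorne \cite{Thorne12} and Barnet-Lamb--Gee--Geraghty--Taylor \cite{BLGGT}. They have been transferred to other groups by composing with a representation $G\to\GL_n$ that preserves the regularity of Hodge--Tate weights; see \cite{E6} for $E_6$ and \cite{PT} for odd spin groups. Such a representation must have one-dimensional weight spaces, and $F_4$ and $E_8$ have no nontrivial representation of this kind. For general $G$ the available tool has been Ramakrishna's method \cite{Ramakrishna}, developed by Patrikis \cite{Patrikis} and Fakhruddin--Khare--Patrikis \cite{FKP}. It constructs lifts after enlarging $S$, but it gives no upper bound for the dimension of the original ring, nor does it show that this ring has a point of characteristic zero.

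Our observation is that regularity of the composite representation is not needed. Finiteness over weight space is a statement about points with values in $k[[t]]$, for $k$ a finite field. Such a point has no Hodge--Tate weights. After a base change of large local degree, it lies in the special fibre of an ordinary deformation ring of regular weight. We may therefore use the adjoint representation, for every group at once.

Let $\calO$ be the ring of integers of a finite extension of $\Q_p$, with residue field $\F$. Let $G$ be a split simple adjoint group over $\calO$, let $B=TN$ be a Borel subgroup, and put $\widetilde G=\mathrm{Aut}(G)$, a smooth group with identity component $G$. We write $\frakg,\frakb,\ldots$ for the Lie algebras over $\F$. Let $F$ be totally real, and let
\[ \rhobar:\Gamma_{F,S}\longrightarrow \widetilde G(\F) \]
be continuous. Consider the following conditions.
\begin{enumerate}[label=(\alph*)]
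\item\label{H:big} $p>4\dim G+2$, and $\frakg$ is an absolutely irreducible representation of $\Gamma_{F(\zeta_p)}$.
\item\label{H:ord} For every $v|p$ we have $\rhobar(\Gamma_v)\subseteq B(\F)$ and $H^0(\Gamma_v,\frakg/\frakb)=0$.
\item\label{H:odd} $\rhobar$ is odd: $\dim H^0(\Gamma_v,\frakg)=\dim N$ for every $v|\infty$.
\end{enumerate}
The irreducibility in \ref{H:big} holds if the image of $\rhobar$ contains the commutator subgroup of $G(\F_p)$. Allowing outer automorphisms makes \ref{H:odd} possible in every type.

Let $\bP=(P_v)_{v|p}$ be a family of parabolic subgroups containing $B$. A deformation of $\rhobar$ is \emph{$\bP$-ordinary} if, for each $v|p$, its restriction to $\Gamma_v$ can be conjugated into $P_v$ by a residually trivial element of $G$. If $H^0(\Gamma_v,\frakg/\frakp_v)=0$ for all $v|p$, these deformations are classified by a quotient $R_{\bP}$ of the universal deformation ring $R$. Write $\bB$ for the family with every $P_v=B$. The ring $R_{\bB}$ is an algebra over an Iwasawa algebra $\Lambda$, which is a power series ring over $\calO$ in $[F:\Q]\dim T$ variables (see \ref{sec:weight}).

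\begin{mainthm}\label{thm:A}
Assume \ref{H:big}, \ref{H:ord} and \ref{H:odd}. Then $R_{\bB}$ is a complete intersection and a finite free $\Lambda$-module. In particular, it has Krull dimension $1+[F:\Q]\dim T$.
\end{mainthm}

The other parabolics are treated by comparison with this case.

\begin{mainthm}\label{thm:B}
Assume \ref{H:big}, \ref{H:ord} and \ref{H:odd}, and assume that $H^0(\Gamma_v,\frakg/\frakp_v)=H^2(\Gamma_v,\frakp_v/\frakb)=0$ for every $v|p$. Then $R_{\bP}$ is an $\calO$-flat complete intersection of Krull dimension
\[ 1+\sum_{v|p}[F_v:\Q_p]\,(\dim P_v-\dim N). \]
In particular, if $H^2(\Gamma_v,\frakg/\frakb)=0$ for every $v|p$, then $R$ is an $\calO$-flat complete intersection of Krull dimension $1+[F:\Q]\dim B$.
\end{mainthm}

These are the dimensions predicted by Tilouine and Mazur. For $G=E_8$ and $F=\Q$ the theorems apply when $p\ge 997$, and give $\dim R_{\bB}=9$ and $\dim R=129$. We also obtain a lifting theorem of Khare--Wintenberger type. Unlike the lifts in \cite{Patrikis} and \cite{FKP}, these ramify at no new prime.

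\begin{mainthm}\label{thm:C}
Assume \ref{H:big}, \ref{H:ord} and \ref{H:odd}. For each $v|p$ choose a strictly dominant cocharacter $\lambda_v$ of $T$. For each $v\in S$ with $v\nmid p$ choose an irreducible component $\mathcal C_v$ of the spectrum of the universal lifting ring of $\rhobar|_{\Gamma_v}$. Then there is a finite extension $\calO'$ of $\calO$ and a lift $\rho:\Gamma_{F,S}\to\widetilde G(\calO')$ of $\rhobar$ such that:
\begin{enumerate}[label=\arabic*.]
\item for $v\in S$ with $v\nmid p$, the restriction $\rho|_{\Gamma_v}$ is a point of $\mathcal C_v$;
\item for $v|p$, the restriction $\rho|_{\Gamma_v}$ is de Rham, and is conjugate to a $B$-valued representation whose projection to $T$ agrees with $\lambda_v\circ\epsilon$ on an open subgroup of inertia.
\end{enumerate}
\end{mainthm}

We do not prove the conjectures in their full generality. Small primes and small residual images are excluded, as are representations that are not Borel-valued above $p$, and fields that are not totally real. If $\rhobar$ is not odd we still prove that $R_{\bB}$ is finite over $\Lambda$ (\ref{thm:finite}), but the predicted dimension is then smaller than that of $\Lambda$, and we do not establish it.

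Several ingredients have precedents. The closest is the theorem of Allen and Calegari \cite{AC} on the finiteness of \emph{unramified} deformation rings, which also places an irregular deformation problem inside an ordinary one for a unitary group. Tensoring with an auxiliary two-dimensional representation to correct a sign goes back to Calegari \cite{Calegari}. The flatness of ordinary lifting spaces over local fields of large degree was proved, in varying weight, by Thorne \cite{Thorne15}. We give a direct proof of the fixed weight version that we need.

\subsection*{Outline}
Section \ref{sec:def} contains the deformation theory. In \S\ref{sec:local} we bound the number of equations defining a parabolic condition, and prove the local statement that lets us change weight in characteristic $p$. In \S\ref{sec:global} we give presentations of the global rings. Section \ref{sec:aut} states the two automorphic results that we use. In \S\ref{sec:finite} we prove finiteness over $\Lambda$, and in \S\ref{sec:proofs} we deduce Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}.

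\section*{Notation and conventions}

The absolute Galois group of a field $K$ is $\Gamma_K$, and $\Gamma_v=\Gamma_{F_v}$. The set $S$ consists of finite places, and ramification at infinity is always allowed. We write $\epsilon$ for the $p$-adic cyclotomic character, with Hodge--Tate weight $-1$, and $\ebar$ for its reduction. All representations and cochains are continuous, and $h^i=\dim H^i$. We put $m=\dim G$ and $d=[F:\Q]$. We put $d_v=[F_v:\Q_p]$ if $v|p$, and $d_v=0$ otherwise.

We fix a uniformizer $\varpi$ of $\calO$. The category of complete Noetherian local $\calO$-algebras with residue field $\F$ is $\CNL_{\calO}$. If $X$ is a group scheme or a coset space over $\calO$ and $A\in\CNL_{\calO}$, then $\widehat X(A)$ is the set of points of $X(A)$ reducing to the identity element or coset. A \emph{deformation} is a $\widehat G(A)$-conjugacy class of lifts. We say that $A$ has a \emph{presentation of deficiency $e$} if $A\cong\calO[[x_1,\ldots,x_{b+e}]]/(f_1,\ldots,f_b)$ for some $b$.

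\section{Deformation theory}\label{sec:def}

\subsection{Local deformation rings}\label{sec:local}

In this subsection $K$ is a finite extension of $\Q_p$, and $p$ is odd.

\begin{lem}\label{lem:cut}
Let $Q\subseteq P$ be parabolic subgroups of $G$, let $A\in\CNL_{\calO}$, and let $\rho:\Gamma_K\to P(A)$ be a representation whose reduction takes values in $Q(\F)$. Assume $H^0(\Gamma_K,\frakp/\frakq)=0$. There is an ideal $I\subset A$, generated by at most $h^1(\Gamma_K,\frakp/\frakq)$ elements, with the following property. For a morphism $A\to A'$ in $\CNL_{\calO}$, the group $\Gamma_K$ has a fixed point in $\widehat{P/Q}(A')$ if and only if $IA'=0$, and the fixed point is then unique.
\end{lem}

\begin{proof}
The fixed points form a closed formal subscheme of $\widehat{P/Q}$ over $A$, so they are represented by an $A$-algebra $C\in\CNL_{\calO}$. The tangent space of $C/\frakm_AC$ is $H^0(\Gamma_K,\frakp/\frakq)=0$. Hence $C=A/I$ for an ideal $I$, and it remains to bound $\dim I/\frakm_AI$.

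Lift the universal fixed point to a point $x$ over $A/\frakm_AI$. The differences $\rho(\gamma)x-x$ form a $1$-cocycle with values in $(\frakp/\frakq)\otimes I/\frakm_AI$. This gives a linear map
\[ (I/\frakm_AI)^*\longrightarrow H^1(\Gamma_K,\frakp/\frakq). \]
Suppose that a nonzero functional, with kernel $I'/\frakm_AI$, maps to zero. Then $x$ can be modified to a fixed point over $A/I'$. This forces $I\subseteq I'$, which is false. So the map is injective.
\end{proof}

\subsubsection{}\label{sec:ord}
We turn to $\GL_n$. Call $r:\Gamma_K\to\GL_n(\Qbar_p)$ \emph{ordinary of weight $0$} if it is conjugate to an upper triangular representation with diagonal characters
\[ \psi_1,\ \psi_2\epsilon^{-1},\ \ldots,\ \psi_n\epsilon^{1-n}, \]
where the $\psi_i$ are unramified. Such a representation is semistable \cite{PR}. Given $\rbar:\Gamma_K\to\GL_n(\F)$ with universal lifting ring $R^\square_{\rbar}$, let $R^{\ord}_{\rbar}$ be the quotient of $R_{\rbar}^\square$ by the intersection of the kernels of all the $\Qbar_p$-points that are ordinary of weight $0$. This is the semistable ordinary lifting ring of \cite[\S1.4]{BLGGT} with Hodge--Tate weights $\{0,\ldots,n-1\}$.

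\begin{prop}\label{prop:local}
Assume that $\zeta_p\in K$ and $[K:\Q_p]\ge n^2$. Let $r:\Gamma_K\to\GL_n(\F[[t]])$ have trivial reduction $\rbar$. Assume that $r$ is $\GL_n(\F[[t]])$-conjugate to an upper triangular representation with unramified diagonal characters. Then the map $R^\square_{\rbar}\to\F[[t]]$ classifying $r$ factors through $R^{\ord}_{\rbar}$.
\end{prop}

\begin{proof}
Let $C$ classify the upper triangular lifts of $\rbar$ whose $i$th diagonal character is $\epsilon^{1-i}$ times an unramified character. We first show that $C$ is $\calO$-flat.

The maximal pro-$p$ quotient of $\Gamma_K$ is a Demushkin group \cite[Theorem~7.5.11]{NSW}. It has $D=[K:\Q_p]+2$ generators $\gamma_s$ and the single relation
\[ w=\gamma_1^q[\gamma_1,\gamma_2]\cdots[\gamma_{D-1},\gamma_D], \]
where $q\ge3$ is a power of $p$. Let $1+a_i$ be the value of the $i$th unramified character on Frobenius. For $i<j$ let $c_{ij}$ be the vector of length $D$ formed by the $(i,j)$ entries of the images of the $\gamma_s$. Then $C$ is the quotient of the power series ring over $\calO$ in the $a_i$ and the coordinates of the $c_{ij}$ by the $u=n(n-1)/2$ entries $w_{ij}$, $i<j$, of the image of $w$.

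Work modulo $\varpi$, where $\epsilon$ becomes trivial. If $\gamma_s$ maps to $1+X_s$, then $w$ maps to
\[ 1+\sum_s (X_{2s-1}X_{2s}-X_{2s}X_{2s-1}) \]
modulo terms of degree at least $3$. Let $\langle\,,\rangle$ be the standard symplectic form on $\F^D$. Let $e_0\ne0$ be the vector of values on the $\gamma_s$ of the unramified homomorphism $\Gamma_K\to\F_p$ taking Frobenius to $1$. Then $w_{ij}$ has no terms of degree less than $2$, and its quadratic part is
\[ Q_{ij}=(a_i-a_j)\langle e_0,c_{ij}\rangle+\sum_{i<k<j}\langle c_{ik},c_{kj}\rangle . \]

Since $D\ge n^2+2$, we can choose mutually orthogonal hyperbolic pairs $(e_0,f_0)$ and $(e_{ij},f_{ij})$, the latter indexed by $1\le i$ and $i+2\le j\le n$. Restrict to the linear subspace with coordinates $a_i,b_i,x_{ij},y_{ij}$ on which
\[ c_{k,k+1}=b_kf_0+\sum_{j\ge k+2}x_{kj}e_{kj}+y_{k-1,k+1}f_{k-1,k+1},\qquad
c_{kl}=y_{k-1,l}f_{k-1,l}\quad(l\ge k+2). \]
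Here the terms involving $y$ are omitted when $k=1$. On this subspace
\[ Q_{i,i+1}=(a_i-a_{i+1})\,b_i,\qquad Q_{ij}=x_{ij}y_{ij}\quad (j\ge i+2). \]
The $2u$ linear factors appearing here are independent, so these quadrics cut out a cone of codimension $u$ in the subspace. Hence the $Q_{ij}$ cut out a cone of codimension $u$ in the whole space. It follows that $\varpi$ and the $w_{ij}$ form a regular sequence, so $C$ is $\calO$-flat.

Write $r=gr'g^{-1}$ with $r'$ upper triangular as in the statement. Let $\tilde g\in\GL_n(\calO)$ lift $g\bmod t$, and let $C'=C[[Z]]$, where $Z$ is an $n\times n$ matrix of variables. Conjugating the universal representation over $C$ by $\tilde g+Z$ gives a map $R^\square_{\rbar}\to C'$, and the map classifying $r$ factors through it. Every $\Qbar_p$-point of $C'$ is ordinary of weight $0$. So an element of $\ker(R^\square_{\rbar}\to R^{\ord}_{\rbar})$ lies in every maximal ideal of the Jacobson ring $C'[1/p]$. Since $C'$ is flat, it is nilpotent in $C'$. It therefore vanishes in the domain $\F[[t]]$.
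\end{proof}

\subsection{Global deformation rings}\label{sec:global}

From now on $\rhobar$ is as in the introduction and satisfies \ref{H:big} and \ref{H:ord}. By \ref{H:big},
\begin{equation}\label{eq:H0}
H^0(\Gamma_{F,S},\frakg)=H^0(\Gamma_{F,S},\frakg^*(1))=0 .
\end{equation}
In particular the universal deformation ring $R$ exists \cite{Tilouine}. We only consider families $\bP$ with $H^0(\Gamma_v,\frakg/\frakp_v)=0$ for all $v|p$. Applying \ref{lem:cut} to $P_v\subseteq G$ shows that $R_{\bP}$ exists and is a quotient of $R$.

\begin{lem}\label{lem:traces}
The ring $R$ is topologically generated over $\calO$ by the traces of the adjoint representation of the universal deformation.
\end{lem}

\begin{proof}
Let $R'$ be the universal deformation ring of the absolutely irreducible representation $\Ad\circ\rhobar:\Gamma_{F,S}\to\GL(\frakg)$. It is topologically generated by traces \cite{Carayol}. The natural map $R'\to R$ induces on tangent spaces the map
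\[ H^1(\Gamma_{F,S},\frakg)\longrightarrow H^1(\Gamma_{F,S},\mathrm{End}\,\frakg). \]
The trace form on $\mathrm{End}\,\frakg$ restricts to the Killing form on $\frakg$, which is nondegenerate because $p>m$. Thus $\frakg$ is an equivariant direct summand of $\mathrm{End}\,\frakg$. The map on tangent spaces is therefore injective, and $R'\to R$ is surjective.
\end{proof}

\subsubsection{}\label{sec:weight}
For each $v|p$ fix a torsion-free open subgroup $U_v\subseteq\calO_{F_v}^\times$, so that $U_v\cong\Z_p^{d_v}$. Put
\[ \Lambda=\calO\Big[\Big[\prod_{v|p}X^*(T)\otimes U_v\Big]\Big]. \]
A $\bB$-ordinary deformation over $A$ determines homomorphisms $\chi_v:\Gamma_v\to T(A)$, by conjugating into $B$ and projecting to $B/N$. They are well defined by the uniqueness in \ref{lem:cut}. Local class field theory lets us restrict $\chi_v$ to $U_v$, and these restrictions define the map $\Lambda\to R_{\bB}$.

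\subsubsection{}\label{sec:framed}
For $v\in S$ let $R_v^\square$ be the universal lifting ring of $\rhobar|_{\Gamma_v}$, and put $R^{\loc}=\widehat\otimes_{v\in S}R_v^\square$. Let $R^\square$ classify tuples $(\rho,(g_v)_{v\in S})$, with $\rho$ a lift of $\rhobar$ to $A$ and $g_v\in\widehat G(A)$, modulo the action $g\cdot(\rho,(g_v))=(g\rho g^{-1},(gg_v))$ of $\widehat G(A)$. By \eqref{eq:H0}, $R^\square$ is a power series ring over $R$ in $m|S|$ variables. The lifts $g_v^{-1}\rho|_{\Gamma_v}g_v$ make it an $R^{\loc}$-algebra. The next lemma is due to B\"ockle \cite{Bockle} and Kisin \cite{Kisin}, and we recall Kisin's argument.

\begin{lem}\label{lem:relative}
There is an isomorphism $R^\square\cong R^{\loc}[[x_1,\ldots,x_a]]/(f_1,\ldots,f_b)$ with $b-a=\sum_{v|\infty}h^0(\Gamma_v,\frakg)$.
\end{lem}

\begin{proof}
Let $\theta^i:H^i(\Gamma_{F,S},\frakg)\to\bigoplus_{v\in S}H^i(\Gamma_v,\frakg)$ be the restriction map. The relative tangent space of $R^\square$ over $R^{\loc}$ has dimension
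\[ a=\dim\ker\theta^1+\sum_{v\in S}h^0(\Gamma_v,\frakg). \]
Choose a surjection $R^{\loc}[[x_1,\ldots,x_a]]\to R^\square$. Let $J$ be its kernel and $\frakm$ the maximal ideal of its source. A nonzero functional on $J/\frakm J$ defines an extension of $R^\square$ by $\F$. This extension has no $R^{\loc}$-algebra section, because it has the same relative tangent space as $R^\square$.

The obstruction to lifting the universal representation to the extension lies in $\ker\theta^2$. If it vanishes, comparing a global lift with the given local lifts yields a class in $\coker\theta^1$. If that class also vanishes, we obtain a section. Both classes depend linearly on the functional, so
\[ \dim J/\frakm J\le\dim\ker\theta^2+\dim\coker\theta^1 . \]
Let $b$ be the right side. The map $\theta^2$ is surjective by \eqref{eq:H0} and Poitou--Tate duality. The local and global Euler characteristic formulas now give
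\[ b-a=\sum_{v\in S}(h^1-h^0-h^2)(\Gamma_v,\frakg)-(h^1-h^2)(\Gamma_{F,S},\frakg)
=dm-\sum_{v|\infty}\big(m-h^0(\Gamma_v,\frakg)\big), \]
as required.
\end{proof}

Put $e_{\bP}=\sum_{v|p}d_v(\dim P_v-\dim N)$. Note that $1+e_{\bB}=\dim\Lambda$. Let $R_{\bP}^\square=R^\square\otimes_RR_{\bP}$. Given components $\mathcal C=(\mathcal C_v)$ as in Theorem \ref{thm:C}, let $R^\square_{\bB,\mathcal C}$ be the quotient of $R^\square_{\bB}$ by the corresponding minimal primes of the rings $R_v^\square$. Minimal primes are stable under conjugation by the formal group $\widehat G$. So $R^\square_{\bB,\mathcal C}$ is a power series ring in $m|S|$ variables over a quotient $R_{\bB,\mathcal C}$ of $R_{\bB}$.

\begin{prop}\label{prop:lower}
Assume \ref{H:odd}.
\begin{enumerate}[label=\arabic*.,ref=\arabic*]
\item\label{lower:pres} $R_{\bP}$ has a presentation of deficiency $e_{\bP}$.
\item\label{lower:comp} $\dim R_{\bB,\mathcal C}\ge\dim\Lambda$.
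\end{enumerate}
\end{prop}

\begin{proof}
Let $H$ be a smooth group with Lie algebra $\mathfrak h$. The ring of $H$-valued lifts of a residual representation of $\Gamma_v$ has a presentation with $\dim Z^1(\Gamma_v,\mathfrak h)$ generators and $h^2(\Gamma_v,\mathfrak h)$ relations. Its deficiency is $(1+d_v)\dim H$. In particular $R_v^\square$ has a presentation of deficiency $m$ when $v\nmid p$.

For $v|p$, let $R_v^{P_v}$ be the quotient of $R_v^\square$ over which there is a fixed point in $\widehat{G/P_v}$. Since the fixed point is unique, a section of $\widehat G\to\widehat{G/P_v}$ identifies $R_v^{P_v}$ with a power series ring in $m-\dim P_v$ variables over the ring of $P_v$-valued lifts. So it has a presentation of deficiency $m+d_v\dim P_v$.

Base changing \ref{lem:relative} and using \ref{H:odd}, we find that $R^\square_{\bP}$ has a presentation of deficiency
\[ m|S|+\sum_{v|p}d_v\dim P_v-d\dim N=m|S|+e_{\bP}. \]
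Setting the $m|S|$ framing variables to zero proves part \ref{lower:pres}.

Each $\mathcal C_v$ has dimension at least $1+m$, by Krull's theorem. Moreover $\dim A\widehat\otimes_{\calO}A'\ge\dim A+\dim A'-1$ for $A,A'\in\CNL_{\calO}$. The same base change therefore gives $\dim R^\square_{\bB,\mathcal C}\ge1+m|S|+e_{\bB}$, which is part \ref{lower:comp}.
\end{proof}

\section{Automorphic theory}\label{sec:aut}

Fix $\iota:\Qbar_p\xrightarrow{\sim}\mathbb C$ and an even integer $n$. We use the terminology of \cite[\S2.1]{BLGGT}. In particular, a regular algebraic cuspidal polarized automorphic representation $(\pi,\chi)$ of $\GL_n$ over a totally real or CM field has a residual Galois representation $\rbar_\iota(\pi)$, with multiplier $\ebar^{\,1-n}\rbar_\iota(\chi)$.

\subsection{Potential automorphy}

The following is a special case of \cite[Theorem~3.1.2]{BLGGT}.

\begin{thm}\label{thm:potaut}
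Let $F$ be totally real, let $p$ be odd, and let $M/F$ be a finite Galois extension. Let $\rbar:\Gamma_F\to\GSp_n(\overline\F_p)$ have multiplier $\ebar^{\,1-n}$. Then there is a finite totally real extension $F'/F$, linearly disjoint from $M$, and an $\iota$-ordinary regular algebraic cuspidal polarized automorphic representation $(\pi,\chi)$ of $\GL_n(\A_{F'})$ of weight $0$, such that $\rbar_\iota(\pi)\cong\rbar|_{\Gamma_{F'}}$ and $\rbar_\iota(\chi)=1$.
\end{thm}

These properties of $\pi$ persist under base change to a solvable CM extension of $F'$ over which $\rbar$ is irreducible; see \cite[\S2.2]{BLGGT} and \cite[\S5]{Geraghty}.

\subsection{Ordinary deformation rings for unitary groups}

\subsubsection{}\label{sec:Gn}
Let $L$ be an imaginary CM field with maximal totally real subfield $L^+$. Let $\calG_n=(\GL_n\times\GL_1)\rtimes\{1,\jmath\}$ be the group of \cite[\S2.1]{CHT}, with its character $\nu$. Suppose that $r:\Gamma_{L^+}\to\GL_n(A)$ preserves a perfect alternating form $\omega$ up to the multiplier $\epsilon^{1-n}$, and let $c$ be a complex conjugation. Since $\epsilon^{1-n}(c)=-1$, the pairing $\omega(x,r(c)y)$ is symmetric. By \cite[Lemma~2.1.1]{CHT} it determines an extension of $r|_{\Gamma_L}$ to a homomorphism
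\[ r^\sharp:\Gamma_{L^+}\longrightarrow\calG_n(A),\qquad \nu\circ r^\sharp=\epsilon^{1-n}. \]
This construction commutes with change of the ring $A$.

The next theorem is a special case of \cite[Theorem~10.2]{Thorne12}, in the form recorded in \cite[Theorem~2.4.2]{BLGGT}. It rests on the patching argument of \cite{Geraghty}. We take $\calO$ sufficiently large.

\begin{thm}\label{thm:thorne}
Assume $p\ge2(n+1)$ and $\zeta_p\notin L$. Let $\Sigma$ be a finite set of finite places of $L^+$, containing those above $p$, all of which split in $L$. Choose a place $\tilde v$ of $L$ above each $v\in\Sigma$. Let $(\pi,\chi)$ be an $\iota$-ordinary regular algebraic cuspidal polarized automorphic representation of $\GL_n(\A_L)$, unramified outside $\Sigma$, such that $\rbar_\iota(\chi)=1$ and $\rbar_\iota(\pi)|_{\Gamma_{L(\zeta_p)}}$ is absolutely irreducible. Let $\overline s:\Gamma_{L^+}\to\calG_n(\F)$ be an extension of $\rbar_\iota(\pi)$ with $\nu\circ\overline s=\ebar^{\,1-n}$.

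Consider the deformations $s$ of $\overline s$ such that $\nu\circ s=\epsilon^{1-n}$, such that $s|_{\Gamma_L}$ is unramified outside $\Sigma$, and such that for each $v|p$ the lift $s|_{\Gamma_{L_{\tilde v}}}$ factors through the ring $R^{\ord}$ of \ref{sec:ord}. The universal ring for these deformations is a finite $\calO$-module.
\end{thm}

\section{The main theorems}

\subsection{Finiteness over weight space}\label{sec:finite}

We first prove a rigidity statement in characteristic $p$. It involves no condition at the infinite places, and the diagonal characters above $p$ need not be distinct.

\begin{prop}\label{prop:rigid}
Let $F$ be totally real, let $m\ge1$, and let $k$ be a finite field of characteristic $p>4m+2$. Let $\tau:\Gamma_{F,S}\to\GL_m(k[[t]])$ preserve a perfect symmetric bilinear form. Assume that:
\begin{enumerate}[label=(\roman*)]
\item the reduction $\overline\tau$ is absolutely irreducible on $\Gamma_{F(\zeta_p)}$;
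\item for each $v|p$, the restriction $\tau|_{\Gamma_v}$ is $\GL_m(k[[t]])$-conjugate to an upper triangular representation whose diagonal characters have finite order on inertia.
\end{enumerate}
Then $\tau$ has finite image.
\end{prop}

\begin{proof}
We may enlarge $k$ freely, and we take it to be the residue field of a sufficiently large coefficient ring $\calO$. Let $M_0$ be the extension of $F(\zeta_p)$ cut out by $\overline\tau$. By Hilbert irreducibility there is an elliptic curve over $F$ whose mod $p$ representation $\overline\sigma$ satisfies $\overline\sigma(\Gamma_{M_0})=\SL_2(\F_p)$. Enlarge $S$ to contain its places of bad reduction. Put $n=2m$ and
\[ r=\tau\otimes\overline\sigma\otimes\ebar^{\,-m}:\Gamma_{F,S}\longrightarrow\GL_n(k[[t]]). \]
Then $r$ preserves a perfect alternating form up to the multiplier $\ebar\cdot\ebar^{\,-2m}=\ebar^{\,1-n}$. The image of $\Gamma_{F(\zeta_p)}$ under $(\overline\tau,\overline\sigma)$ is the product $\overline\tau(\Gamma_{F(\zeta_p)})\times\SL_2(\F_p)$. Hence $\rbar$ is absolutely irreducible on $\Gamma_{F(\zeta_p)}$.

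Let $M$ be the extension of $M_0$ cut out by $\overline\sigma$, and take $F'$ and $\pi$ as in \ref{thm:potaut}. By \cite[Lemma~4.1.2]{CHT} there is a solvable totally real extension $L^+/F'$, linearly disjoint from $MF'$, such that for each place $w|p$ of $L^+$:
\begin{itemize}
\item $\overline\tau$, $\overline\sigma$ and $\ebar$ are trivial on $\Gamma_{L_w^+}$;
\item $[L^+_w:\Q_p]\ge n^2$.
\end{itemize}
Let $\Sigma$ be the set of places of $L^+$ lying above $S$ or above a place where $\pi$ ramifies. Choose an imaginary quadratic field, not contained in $ML^+$, in which all the rational primes below $\Sigma$ split. Let $L$ be its compositum with $L^+$.

The field $L$ is linearly disjoint from $M$ over $F$. So $\zeta_p\notin L$, and $\rbar$ is absolutely irreducible on $\Gamma_{L(\zeta_p)}$. Also $p\ge 2(n+1)$. Thus \ref{thm:thorne} applies to the base change of $\pi$ to $L$ and to $\overline s=(\rbar|_{\Gamma_{L^+}})^\sharp$. Let $R_L$ be the resulting finite $\calO$-algebra.

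We claim that $(r|_{\Gamma_{L^+}})^\sharp$ is a $k[[t]]$-point of $R_L$. Only the condition above $p$ needs checking. For $w|p$ in $L$, the restriction $r|_{\Gamma_{L_w}}$ is the sum of two copies of $\tau|_{\Gamma_{L_w}}$. It has trivial reduction and is conjugate to an upper triangular representation. The diagonal characters take values in the torsion-free group $1+tk[[t]]$ and have finite order on inertia, so they are unramified. The claim now follows from \ref{prop:local}.

The image of $R_L\to k[[t]]$ is a finite $k$-algebra, so it equals $k$. Hence $r|_{\Gamma_L}$ is conjugate to a representation with values in $\GL_n(k)$. It follows that $\tau$ is trivial on an open subgroup.
\end{proof}

\begin{thm}\label{thm:finite}
Assume \ref{H:big} and \ref{H:ord}. Then $R_{\bB}$ is a finite $\Lambda$-module.
\end{thm}

\begin{proof}
By the topological Nakayama lemma it suffices to show that $R_{\bB}/\frakm_\Lambda R_{\bB}$ is Artinian. Suppose that it is not. Then it has a quotient that is a one-dimensional domain. The normalization of this quotient is $k[[t]]$ for a finite extension $k/\F$. We obtain a local homomorphism
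\[ \phi:R_{\bB}\longrightarrow k[[t]] \]
that kills $\frakm_\Lambda$ and has infinite image. Let $\rho_\phi$ be a lift in the corresponding deformation class, and put $\tau=\Ad\circ\rho_\phi$.

The representation $\tau$ preserves the Killing form, which is perfect. It satisfies (i) of \ref{prop:rigid} by \ref{H:big}. For $v|p$, the restriction $\rho_\phi|_{\Gamma_v}$ is conjugate into $B(k[[t]])$, so $\tau|_{\Gamma_v}$ is conjugate to an upper triangular representation. Its diagonal characters are the $\alpha\circ\chi_v$, for $\alpha$ a root, together with $\dim T$ copies of the trivial character. Since $\phi$ kills $\frakm_\Lambda$, the homomorphism $\chi_v$ is trivial on $U_v$. So (ii) holds as well.

By \ref{prop:rigid}, $\tau$ has finite image. Its traces are then algebraic over $k$, hence lie in $k$. By \ref{lem:traces} the image of $\phi$ is contained in $k$. This is a contradiction.
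\end{proof}

\subsection{The proofs of Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}}\label{sec:proofs}

\subsubsection{Proof of Theorem \ref{thm:A}}
By \ref{thm:finite} we have $\dim R_{\bB}\le\dim\Lambda=1+e_{\bB}$. By part \ref{lower:pres} of \ref{prop:lower}, $R_{\bB}$ has a presentation of deficiency $e_{\bB}$. The relations in this presentation therefore form a regular sequence, and $R_{\bB}$ is a complete intersection of dimension $\dim\Lambda$. It is thus a maximal Cohen--Macaulay module over the regular local ring $\Lambda$, and it is free by the Auslander--Buchsbaum formula. \qed

\subsubsection{Proof of Theorem \ref{thm:B}}
For each $v|p$, conjugate the restriction to $\Gamma_v$ of the universal representation over $R_{\bP}$ into $P_v(R_{\bP})$. We have $H^0(\Gamma_v,\frakp_v/\frakb)=0$ by \ref{H:ord}, so \ref{lem:cut} applies to $B\subseteq P_v$ and gives an ideal $I_v\subset R_{\bP}$. Since $H^2(\Gamma_v,\frakp_v/\frakb)=0$, the local Euler characteristic formula shows that $I_v$ is generated by $d_v(\dim P_v-\dim B)$ elements.

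A fixed point in $\widehat{G/B}$ maps to the unique fixed point in $\widehat{G/P_v}$, so it lies in $\widehat{P_v/B}$. Hence $R_{\bB}=R_{\bP}/\sum_vI_v$. Theorem \ref{thm:A} now gives
\[ \dim R_{\bP}/\varpi\ \le\ \dim R_{\bB}/\varpi+\sum_{v|p}d_v(\dim P_v-\dim B)\ =\ e_{\bP}. \]
Write $R_{\bP}=\calO[[x_1,\ldots,x_{b+e_{\bP}}]]/(f_1,\ldots,f_b)$, using part \ref{lower:pres} of \ref{prop:lower}. The inequality shows that $\varpi,f_1,\ldots,f_b$ is a regular sequence. So $R_{\bP}$ is an $\calO$-flat complete intersection of dimension $1+e_{\bP}$. The last assertion of the theorem is the case in which every $P_v$ is $G$. \qed

\subsubsection{Proof of Theorem \ref{thm:C}}
The ring $R_{\bB,\mathcal C}$ is finite over the domain $\Lambda$ by \ref{thm:finite}. It has dimension at least $\dim\Lambda$ by part \ref{lower:comp} of \ref{prop:lower}. Hence $\Spec R_{\bB,\mathcal C}\to\Spec\Lambda$ is surjective.

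The restrictions of the characters $\lambda_v\circ\epsilon$ to the $U_v$ define a point $\Lambda\to\calO$. Choose a prime of $R_{\bB,\mathcal C}$ above it, and let $\calO'$ be the normalization of the quotient by this prime. We obtain a lift $\rho:\Gamma_{F,S}\to\widetilde G(\calO')$, and it remains only to see that $\rho$ is de Rham at each $v|p$.

Conjugate $\rho|_{\Gamma_v}$ into $B$. Let $\mathrm{Fil}^i$ be the sum of the weight spaces of $\lambda_v$ of weight at least $i$ in the Lie algebra of $G$. This filtration is stable under $B$. Since $\lambda_v$ is strictly dominant, $N$ acts trivially on its graded pieces. So an open subgroup of inertia acts on $\mathrm{gr}^i$ through $\epsilon^i$. By \cite{PR}, the representation $\Ad\circ\rho|_{\Gamma_v}$ is potentially semistable. As $\Ad$ is faithful, $\rho|_{\Gamma_v}$ is de Rham. \qed

\begin{rmk}
The hypotheses can be met for every $G$ and every $p>4m+2$. Let $\mu$ be the sum of the positive coroots. By the potential solution of the inverse Galois problem with local conditions \cite[Proposition~3.2]{Calegari}, there is a totally real field $F$ in which $p$ splits completely, and a surjection $\rhobar:\Gamma_F\to\widetilde G(\F_p)$, such that complex conjugations map to conjugates of the Chevalley involution and $\rhobar|_{\Gamma_v}=\mu\circ\ebar$ for a suitable decomposition group at each $v|p$. For every root $\alpha$, the character $\alpha\circ\mu\circ\ebar$ is an even power of $\ebar$ with exponent nonzero and of absolute value less than $p-1$. It therefore differs from both $1$ and $\ebar$. All three theorems apply to this $\rhobar$, for every $\bP$ and every $S$ containing the ramified places and those above $p$.
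\end{rmk}

\end{document}
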